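\documentclass[12pt]{amsart}

\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{theorem}[thm]{Theorem}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\de}{\delta}
\newcommand{\ve}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\ka}{\varkappa}
\newcommand{\Om}{\Omega}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EC}{\mathcal{E}}
\newcommand{\KC}{\mathcal{K}}
\newcommand{\LC}{\mathcal{L}}
\newcommand{\MC}{\mathcal{M}}
\newcommand{\PC}{\mathcal{P}}
\newcommand{\SC}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ex}{\mathrm{ex}\,}
\newcommand{\tr}{\mathrm{tr}\,}
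\newcommand{\sign}{\mathrm{sign}\,}
\newcommand{\supp}{\mathrm{supp}\,}
\newcommand{\conv}{\mathrm{conv}\,}
\newcommand{\cconv}{\overline{\mathrm{conv}}\,}
\def\leq{\leqslant}
\def\geq{\geqslant}

\begin{document}

\title[Uniform versions of Birkhoff's theorem]
{Uniform versions of Birkhoff's theorem\\ for a family of probability spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove versions of the theorems of Birkhoff and K\"onig for overlapping
probability spaces, in which the number of terms does not depend on the
number of spaces. In particular, the ratio of the chromatic index of a
hypergraph to its fractional chromatic index is at most polylogarithmic in
the rank, and the ratio of the chromatic number of a graph to its fractional
chromatic number is at most polylogarithmic in the maximum degree. It also
follows that a graph of bounded degree has property A if and only if its
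dimension growth is polynomial.
\end{abstract}

\maketitle

A matrix with nonnegative entries is called {\it substochastic} if none of its
row and column sums exceeds one. If, in addition, all its entries are 0 or 1
then it is a {\it partial permutation matrix}. The theorems of Birkhoff
\cite{Bi1} and K\"onig \cite{Ko} show that a finite substochastic matrix
\begin{enumerate}
\item[(I)]
is a convex combination of partial permutation matrices,
\item[(II)]
is the arithmetic mean of $m$ partial permutation matrices, provided that its
entries are multiples of $1/m$.
\end{enumerate}
The number of terms in (II) is not affected by the size of the matrix.
Rounding the entries down, we see that every substochastic matrix, however
large,
\begin{enumerate}
\item[(II$'$)]
differs from a mean of $m$ partial permutation matrices by at most $1/m$ in
each entry.
\end{enumerate}

Safarov \cite{Sa} replaced the rows and columns with an arbitrary family
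$\Ga=\{\Om_1,\Om_2,\ldots\}$ of countable sets. Substochastic matrices then
turn into the set $\SC^0(\Ga)$ of nonnegative functions whose sum over each
$\Om_j$ is at most one, and partial permutation matrices turn into its subset
$\PC^0(\Ga)$ of functions with values 0 and 1. Suppose that no point lies in
more than $k$ of the sets $\Om_j$; for matrices $k=2$. Since $\SC^0(\Ga)$ may
have fractional extreme points, (I) is no longer automatic. One can still ask
whether a function which satisfies (I) must satisfy some form of (II) and
(II$'$), with bounds independent of the number of sets.

This question has arisen in several guises.
\begin{enumerate}
\item[$\bullet$]
Birkhoff's problem 111 \cite{Bi2} asks for an infinite version of (I). The
solutions in \cite{Ke} and \cite{Sa} use topologies in which the error is not
uniform over the sets $\Om_j$. For the uniform norm there are
counterexamples, see \cite{Is} and \cite[Remark 3.7]{Sa}.
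\item[$\bullet$]
Random sampling and greedy covering give forms of (II$'$) and (II) in which
the number of terms grows logarithmically with the number of points
\cite{Al}, \cite{L1}. The local lemma \cite{EL} removes such logarithms when
the underlying variables are independent. A measure on $\PC^0(\Ga)$ with a
given barycentre need not have any independence.
\item[$\bullet$]
In the language of hypergraphs, (II) says that the chromatic index $\chi$
equals the fractional chromatic index $\chi^*$, and $k$ is the rank. Kahn
\cite{K1} conjectured that for fixed $k$ the two are asymptotically equal,
even for list colourings. This is known for $k=2$ \cite{K2} and for small
codegrees \cite{PS}, \cite{K1}; see the survey \cite{KKKMO}. Greedy colouring
gives $\chi\leq k\chi^*$. The conjecture of Alon and Kim \cite{AK}, studied in
\cite{FHK} and proved in the recent preprint \cite{QLS}, improves the factor
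to $k-1+1/k+o(1)$.
\item[$\bullet$]
In coarse geometry, Yu's property A \cite{Yu} is a fractional counterpart of a
bound on dimension. It follows from polynomial \cite{Dr} and even from
subexponential \cite{Oz} dimension growth. The possible rates of dimension
growth were investigated in \cite{DS}.
\end{enumerate}

We show that both (II) and (II$'$) survive, up to polylogarithmic factors
which depend only on local parameters. Theorem \ref{T3.5} states that
\begin{equation*}
\chi\ \leq\ C\,(\log k)^{56}\,\chi^*\tag{$*$}
\end{equation*}
for every family of multiplicity at most $k$, where $k\geq2$ and $C$ is an
absolute constant. As a special case, every graph of maximum degree
$\Delta\geq2$ satisfies
$$
\chi(G)\ \leq\ C\,(\log\Delta)^{56}\,\chi_f(G),
$$
where $\chi_f$ is the fractional chromatic number. To our knowledge, the
earlier bounds which do not involve the number of vertices had the factors
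$k^{1-o(1)}$ and $\Delta^{1-o(1)}$ in place of the logarithms (compare
\cite{Mo}). We have not tried to optimize the exponent 56; it cannot be made
smaller than one.

Theorem \ref{T3.4} is the corresponding form of (II$'$). It applies to every
set of functions on a graph which is closed under cutting and pasting. Each
point of the closed convex hull of such a set lies uniformly within $\ve$ of a
mean of $C(\ve^{-1}\log\Delta)^{56}$ of its elements. From this we deduce the
converse of the theorems of Dranishnikov and Ozawa for graphs of bounded
degree (Theorem \ref{T3.9}). In particular, all finitely generated amenable
groups have polynomial dimension growth.

In Section 2 we prove (II$'$) with a polynomial number of terms. This is
already enough to describe the closure of $\conv\PC^0(\Ga)$ in the uniform
norm (Theorem \ref{T2.3}). It also gives Kahn's asymptotic equality, in every
rank and for list colourings, whenever the number of distinct edges at a
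vertex is $o(\chi^*)$ (Theorem \ref{T2.4}). The argument is related to the
method of multiplicative weights \cite{AHK}, but the weights are supplied by a
discrete Schr\"odinger operator.

In Section 3 we reduce the number of terms from polynomial to
polylogarithmic. The main step, Lemma \ref{L3.2}, is proved by minimizing a
nonlinear analogue of the Perron eigenvalue. The count of dimensions in its
proof is in the spirit of \cite{BF}, second variations of regularized maxima
were used in \cite{PV}, and the Ornstein--Uhlenbeck operator enters as in
Stein's method \cite{Ba}.

\section{Notation and definitions}

\subsection{Notation}\label{S1.1}

Throughout the paper $\Om$ is a finite or countable set.
\begin{enumerate}
\item[$\bullet$]
$C$ denotes positive absolute constants, which may differ from line to line.
\item[$\bullet$]
$\#\,A$ is the cardinality of a set $A$, and $\one_A$ is its characteristic
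function.
\item[$\bullet$]
$\conv\KC$ and $\ex\KC$ are the convex hull and the set of extreme points of a
set of functions $\KC$.
\item[$\bullet$]
$\cconv\KC$ is the closure of $\conv\KC$ under pointwise convergence.
\end{enumerate}
If $\KC\subseteq[0,1]^\Om$ is closed under pointwise convergence then it is
compact. In this case $\cconv\KC$ consists of the expectations of random
elements of $\KC$, and $\ex\cconv\KC\subseteq\KC$ by Milman's theorem.

If $G$ is a graph with the vertex set $\Om$ then
\begin{enumerate}
\item[$\bullet$]
$g\sim h$ means that the distinct vertices $g$ and $h$ are adjacent,
\item[$\bullet$]
$U(g):=\{g\}\cup\{h:h\sim g\}$ and $d(G):=\sup_g\#\,U(g)$,
\item[$\bullet$]
two subsets of $\Om$ are {\it separated} if they are disjoint and no edge
joins them.
\end{enumerate}

For a family $\Ga=\{\Om_1,\Om_2,\ldots\}$ with the union $\Om$ we follow
\cite{Sa}:
\begin{enumerate}
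\item[$\bullet$]
$\ka(\Om)$ is the supremum over $g\in\Om$ of the number of sets $\Om_j$
containing $g$;
\item[$\bullet$]
$\|w\|_\SC:=\sup_j\sum_{g\in\Om_j}|w(g)|$;
\item[$\bullet$]
$\SC^0(\Ga):=\{w\geq0:\|w\|_\SC\leq1\}$ and
$\PC^0(\Ga):=\SC^0(\Ga)\cap\{0,1\}^\Om$;
\item[$\bullet$]
two points are adjacent in the {\it associated graph} if some $\Om_j$ contains
both of them.
\end{enumerate}

\subsection{Local sets}\label{S1.2}

\begin{definition}\label{D1.1}
A nonempty set $\KC\subseteq[0,1]^\Om$ is {\it local} with respect to a graph
$G$ if it is closed under pointwise convergence, and
$u\one_A+v\one_B\in\KC$ for all $u,v\in\KC$ and all separated sets $A$, $B$.
\end{definition}

The set $B$ may be empty, so $u\one_A\in\KC$ for every $A$. By induction, one
can paste together any finite number of elements of $\KC$ on pairwise
separated sets.

\begin{example}\label{E1.2}
The sets $\SC^0(\Ga)$ and $\PC^0(\Ga)$ are local with respect to the
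associated graph, because no $\Om_j$ can meet both of two separated sets.
\end{example}

\begin{example}\label{E1.3}
Let $\{E_g\}_{g\in\Om}$ be a finite family of events in a product space, where
$E_g$ is determined by the coordinates from a set $I_g$. Join $g$ and $h$
whenever $I_g\cap I_h\ne\varnothing$. The functions $\one_A$ such that
$\cap_{g\in A}E_g\ne\varnothing$ form a local set. Its convex hull contains
the function $g\mapsto\mathbb P(E_g)$ for every probability measure
$\mathbb P$.
\end{example}

\subsection{The numbers $\chi$ and $\chi^*$}\label{S1.3}

Given a family $\Ga$ and a function $\mu:\Om\to\N$, let
\begin{enumerate}
\item[$\bullet$]
$\chi(\mu)$ be the least number of functions from $\PC^0(\Ga)$ with the sum
$\mu$,
\item[$\bullet$]
$\chi^*(\mu)$ be the least $t$ such that $\mu/t\in\cconv\PC^0(\Ga)$.
\end{enumerate}
We allow the value $\infty$. Clearly, $1\leq\chi^*(\mu)\leq\chi(\mu)$.

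Let us regard the sets $\Om_j$ as the vertices of a hypergraph, and a point
$g$ as the edge $\{\Om_j:g\in\Om_j\}$ taken in $\mu(g)$ copies. Every finite
hypergraph, possibly with multiple edges, arises in this way if we allow
repetitions in $\Ga$. Its rank is $\ka(\Om)$, its matchings are the elements
of $\PC^0(\Ga)$, and $\chi(\mu)$ and $\chi^*(\mu)$ are its chromatic index and
fractional chromatic index. The {\it list chromatic index} $\chi_\ell(\mu)$ is
the least $N$ with the following property: whenever each copy of each edge is
given a list of $N$ colours, the copies can be coloured from their lists so
that intersecting copies get different colours. Obviously,
$\chi(\mu)\leq\chi_\ell(\mu)$.

\begin{example}\label{E1.4}
Let $G$ be a graph without isolated vertices and $\Ga$ be the family of its
edges. Then $\ka(\Om)$ is the maximum degree of $G$, and $\chi(1)$ and
$\chi^*(1)$ are the chromatic number $\chi(G)$ and the fractional chromatic
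number $\chi_f(G)$.
\end{example}

\section{Uniform approximation}

\subsection{A rounding lemma}\label{S2.1}

Let $d(G)<\infty$. Fix $\eta>0$ and a function $q:\Om\to(0,1]$, and denote
$$
a(g):=\sum_{h\sim g}q(h),\qquad b(g):=\sum_{h\sim g}\max\{q(g),q(h)\}.
$$
We shall say that a pair $(\KC,w)$ is {\it admissible} if $\KC$ is local and
$w=\E u$, where $u$ is a random element of $\KC$ such that
$\mathbb P(u(g)\ne0)\leq q(g)$ for all $g$. We write $\hat v$ for the
characteristic function of the support of $v$.

\begin{lemma}\label{L2.1}
Suppose that at the $n$th step, $n=1,2,\ldots$, we are given an admissible
pair $(\KC_n,w_n)$, which may depend on the functions $v_1,\ldots,v_{n-1}$
chosen earlier. Then at each step one can specify a positive summable function
$y_n$ with the following property. If each $v_n$ is an arbitrary maximizer of
the sum $\sum_gy_n(g)v(g)$ over $v\in\KC_n$ then
\begin{equation}\label{2.1}
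\sum_{n\leq N}\bigl(w_n(g)-v_n(g)\bigr)\ <\
\eta\,a(g)\sum_{n\leq N}\hat v_n(g)+(1+\eta^{-1})\,b(g)+1
\end{equation}
for all $g\in\Om$ and $N\in\N$.
\end{lemma}

\begin{proof}
Let $c_{gh}:=(1+\eta^{-1})\max\{q(g),q(h)\}$, and let $A_0$ be the bounded
self-adjoint operator in $l^2(\Om)$ with the quadratic form
$\sum c_{gh}(\xi(g)-\xi(h))^2$, where the sum is over the edges of $G$.
Identifying functions with multiplication operators, we define
$$
A_n\ :=\ A_{n-1}+2^{-n}+v_n-w_n+\eta\,a\,\hat v_n\,.
$$
We shall choose $y_n$ so that $A_n\geq0$ for all $n$. Then the diagonal
entries of $A_N$ are nonnegative, which implies \eqref{2.1}.

\smallskip\noindent 1. \
Assume that $A_{n-1}\geq0$. The operator $A:=A_{n-1}+2^{-n}$ is invertible and
its off-diagonal entries are nonpositive. If $t>\|A\|$ then all terms of the
series $A^{-1}=t^{-1}\sum_{i\geq0}(1-A/t)^i$ have nonnegative entries. Let us
fix a strictly positive $\psi\in l^2(\Om)$ and put $\phi:=A^{-1}\psi$. Then
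$\phi$ is strictly positive, and we take $y=y_n:=\phi^2$.

If $f$ has a finite support and $\xi=\phi f$ then, by the usual ground state
representation,
\begin{equation}\label{2.2}
\langle A\xi,\xi\rangle\ =\
\sum_{\text{edges}}c_{gh}\,\phi(g)\phi(h)\,(f(g)-f(h))^2
+\sum_gf(g)^2\phi(g)\psi(g).
\end{equation}

\smallskip\noindent 2. \
Let $v:=v_n$, $w:=w_n=\E u$ and $y_{gh}:=\min\{y(g),y(h)\}$. Given a finite
set $F$, consider the sets $F\cap\supp u$ and $\supp v\setminus F$. For each
edge which joins them, let us delete an endpoint with the smaller value of
$y$. The remaining sets are separated, so pasting $u$ and $v$ on them we get
an element of $\KC_n$. Since $v$ is a maximizer,
$$
\sum_{g\in F}y(g)\,(u(g)-v(g))\ \leq\
\sum_{g\in F,\ h\notin F,\ g\sim h}\hat u(g)\,\hat v(h)\,y_{gh}\,.
$$
Taking the expectation, substituting $F=\{f^2>s\}$ and integrating over $s>0$,
we obtain
\begin{equation}\label{2.3}
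\sum_g(w(g)-v(g))\,\xi(g)^2\ \leq\
\sum_h\sum_{g\sim h}q(g)\,\hat v(h)\,y_{gh}\,\bigl(f(g)^2-f(h)^2\bigr)_+\,.
\end{equation}

\smallskip\noindent 3. \
We have $y_{gh}\leq\phi(h)^2$, $y_{gh}\leq\phi(g)\phi(h)$ and
$$
f(g)^2-f(h)^2\ \leq\ \eta f(h)^2+(1+\eta^{-1})(f(g)-f(h))^2.
$$
Each edge contributes at most one nonzero term to the right hand side of
\eqref{2.3}. In view of \eqref{2.2}, the right hand side does not exceed
$$
\eta\sum_ha(h)\,\hat v(h)\,\xi(h)^2+\langle A\xi,\xi\rangle.
$$
Thus $\langle A_n\xi,\xi\rangle\geq0$ for all finitely supported $\xi$, and so
$A_n\geq0$.
\end{proof}

\subsection{The closure in the uniform norm}\label{S2.2}

\begin{theorem}\label{T2.2}
Let $\KC$ be local with respect to a graph $G$ with $d(G)\leq d$, and let
$w\in\cconv\KC$. Then for every $N\in\N$ there exist
$v_1,\ldots,v_N\in\ex\cconv\KC\subseteq\KC$ such that
$$
\sup_{g\in\Om}\Bigl|\,w(g)-\frac1N\sum_{n=1}^Nv_n(g)\Bigr|\ \leq\
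\frac{7d}{\sqrt N}\,.
$$
\end{theorem}

\begin{proof}
Let us join distinct points $(g,i)$ and $(h,j)$ of $\Om\times\{0,1\}$ whenever
$h\in U(g)$. For a function $v$ on $\Om$, define $\tilde v(g,0):=v(g)$ and
$\tilde v(g,1):=1-v(g)$. Let $\tilde\KC$ consist of all $z$ such that
$0\leq z\leq\tilde v$ for some $v\in\KC$. Separated subsets of
$\Om\times\{0,1\}$ have separated projections onto $\Om$. Therefore the
compact set $\tilde\KC$ is local.

We apply Lemma \ref{L2.1} with $q\equiv1$, $\eta=N^{-1/2}$ and the same pair
$(\tilde\KC,\tilde w)$ at every step. Since $y_n$ is positive, a maximizer can
be sought among the functions $\tilde v$. The sum $\sum y_n\tilde v$ is a
continuous affine function of $v$, so it attains its maximum at an extreme
point $v_n$ of $\cconv\KC$. We have $a,b\leq2d$. Hence the inequalities
\eqref{2.1} at the points $(g,0)$ and $(g,1)$ give
$$
\Bigl|\sum_{n\leq N}(w(g)-v_n(g))\Bigr|\ \leq\ 4d\sqrt N+2d+1\ \leq\
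7d\sqrt N.\qedhere
$$
\end{proof}

The counterexamples in \cite{Is} and \cite[Remark 3.7]{Sa} violate the
following condition:
\begin{enumerate}
\item[{\bf(i)}]
$\sup_j\sum_{g\in\Om_j}\min\{w(g),\tau\}\to0$ as $\tau\downarrow0$.
\end{enumerate}
For a family of bounded multiplicity there is no other obstruction to uniform
approximation in $\SC^0(\Ga)$.

\begin{theorem}\label{T2.3}
Let $\ka(\Om)<\infty$ and $w\in\SC^0(\Ga)$.
\begin{enumerate}
\item[(1)]
If $w$ satisfies {\bf(i)} then it lies in the $\|\cdot\|_\SC$-closure of
$\conv\ex\SC^0(\Ga)$.
\item[(2)]
The function $w$ lies in the $\|\cdot\|_\SC$-closure of $\conv\PC^0(\Ga)$ if
and only if it belongs to $\cconv\PC^0(\Ga)$ and satisfies {\bf(i)}.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume {\bf(i)} and denote $\Om^\tau:=\{g:w(g)\geq\tau\}$. Then
$\|w-w\one_{\Om^\tau}\|_\SC\to0$ as $\tau\to0$. Each $\Om_j$ contains at most
$1/\tau$ points of $\Om^\tau$, so the associated graph has bounded degrees on
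$\Om^\tau$. Let us apply Theorem \ref{T2.2} to $w\one_{\Om^\tau}$ and the set
of functions from $\SC^0(\Ga)$, or from $\PC^0(\Ga)$, supported in $\Om^\tau$.
The former set is a face of $\SC^0(\Ga)$, so its extreme points are extreme in
$\SC^0(\Ga)$. The error of approximation in the norm $\|\cdot\|_\SC$ is at
most $7\ka(\Om)\tau^{-2}N^{-1/2}$. This proves (1) and the sufficiency in (2).

A convex combination $v$ of $m$ functions from $\PC^0(\Ga)$ is nonzero at no
more than $m$ points of each $\Om_j$. Hence the supremum in {\bf(i)} does not
exceed $\|w-v\|_\SC+m\tau$. This proves the necessity of {\bf(i)}, and that of
the other condition is obvious.
\end{proof}

\subsection{Large multiplicities}\label{S2.3}

In the next theorem $D$ bounds the number of {\it distinct} edges at a vertex
of the hypergraph.

\begin{theorem}\label{T2.4}
Let $\Om$ be finite, $\ka(\Om)\leq k$ and $\#\,\Om_j\leq D$ for all $j$. If
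$t:=\chi^*(\mu)$ then
$$
t\ \leq\ \chi(\mu)\ \leq\ \chi_\ell(\mu)\ \leq\
\bigl\lceil\,t+2k\sqrt{(k+1)Dt}+k(k+1)D\,\bigr\rceil.
$$
In particular, $\chi_\ell(\mu)=(1+o(1))\,t$ if $k$ is fixed and $D/t\to0$.
\end{theorem}

\begin{proof}
Let $N$ be the number on the right hand side, $\eta:=\sqrt{(k+1)D/t}$,
$\rho:=(1+\eta^{-1})k$ and
$$
S:=(1+\eta k)\,t+\rho kD,\qquad q:=S^{-1}\bigl((1+\eta k)\,\mu+\rho\bigr).
$$
Then $N\geq S+\rho D$. The associated graph can be greedily coloured with $kD$
colours, so the constant $(kD)^{-1}$ belongs to $\conv\PC^0(\Ga)$. The
function $q$ is a convex combination of this constant and $\mu/t$. Thus
$q\in\conv\PC^0(\Ga)$, and therefore $a(g)\leq k$ and $b(g)\leq k+kDq(g)$.

Suppose that lists of size $N$ are given, and enumerate all the colours. At
the $n$th step, let $F_n$ be the set of points which have an uncoloured copy
with the $n$th colour in its list. Let $\KC_n$ consist of the functions from
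$\PC^0(\Ga)$ supported in $F_n$, and let $w_n:=q\one_{F_n}$. We choose $v_n$
by Lemma \ref{L2.1} and give the $n$th colour to one such copy of every
$g\in\supp v_n$.

If a copy of $g$ were left uncoloured, we would have
$\sum_nw_n(g)\geq Nq(g)$ and $\sum_nv_n(g)\leq\mu(g)-1$. Then \eqref{2.1}
would give
$$
Nq(g)\ <\ (1+\eta k)\,\mu(g)+\rho+\rho Dq(g)\ =\ (S+\rho D)\,q(g),
$$
which is impossible.
\end{proof}

\begin{remark}\label{R2.5}
The paper \cite{Sa} mainly deals with the sets $\SC(\Ga)$ and $\PC(\Ga)$ of
functions whose sums over all $\Om_j$ are {\it equal} to one. These sets are
not local. Our theorems apply to their elements, but the approximating
functions $v_n$ may have smaller sums over some of the sets $\Om_j$.
\end{remark}

\section{The number of terms}

\subsection{An auxiliary function}\label{S3.1}

For a smooth function $\Psi$ on $\R^N$, we denote its gradient and Hessian by
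$\Psi'$ and $\Psi''$, and put
$$
\LC\Psi(x)\ :=\ \tr\Psi''(x)-x\cdot\Psi'(x).
$$
The norm $|x|$ is Euclidean, and $\sign0:=1$.

\begin{lemma}\label{L3.1}
Let $0<\ve\leq1$, $B\geq\ve^{-1}$ and $a\in[-1,1]^N$. There exists a smooth
function $\Psi$ on $\R^N$ such that, with $\theta:=CB^8/N$,
\begin{enumerate}
\item[(1)]
$\Psi(x)\geq|x|^2/N$ and $\Psi(0)\leq CB^8$;
\item[(2)]
$\LC\Psi\leq2+\theta-\Psi$, \ $|\Psi'|^2\leq\theta\,\Psi$ \ and \
$\Psi''\geq-\theta I$;
\item[(3)]
if $c\geq1$ and $\Psi(x)\leq c\,\ve B$ then
$$
\#\{n:|x_n|\leq\ve\}+\Bigl|\sum_na_n\,\sign x_n\Bigr|\ \leq\
C\sqrt c\,\ve N.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a smooth odd function $\alpha_1:\R\to[-1,1]$ equal to one on $[1,\infty)$,
and a smooth function $\alpha_2:\R\to[0,1]$ equal to one on $[-1,1]$ and to
zero outside $[-2,2]$. Let $Z$ be a standard Gaussian variable and
$$
h_{1,n}(s):=a_n\,\alpha_1(s/\ve),\qquad
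h_{2,n}(s):=\alpha_2(s/\ve)-\E\,\alpha_2(Z/\ve).
$$
Each of these functions $h$ satisfies $|h|\leq1$ and $\E h(Z)=0$. Let
$$
P_th(s):=\E\,h\bigl(e^{-t}s+\sqrt{1-e^{-2t}}\,Z\bigr),\qquad
H_{i,t}(x):=\frac1N\sum_nP_th_{i,n}(x_n).
$$
Then $\partial_tH_{i,t}=\LC H_{i,t}$ and
\begin{gather*}
|H_{i,t}(x)|\leq\min\{1,\ C\ve^{-1}e^{-t}(1+|x|)\},\\
|H'_{i,t}|^2+\|H''_{i,t}\|\leq C\ve^{-2}N^{-1}e^{-2t},
\end{gather*}
where $\|\cdot\|$ is the operator norm. Define
$$
R(x):=\sum_{i=1}^2\int_0^\infty e^tH_{i,t}(x)^2\,dt,\qquad
\Psi(x):=B^6R(x)+|x|^2/N.
$$
Since $R(0)\leq C\ve^{-2}$, we have (1).

Using the identity $\LC(H^2)=\partial_t(H^2)+2|H'|^2$ and integrating by
parts, we get $\LC R\leq-R+C\ve^{-2}N^{-1}$. The Cauchy--Schwarz inequality
gives $|R'|^2\leq C\ve^{-2}N^{-1}R$, and the inequality $(H^2)''\geq2HH''$
gives $R''\geq-C\ve^{-2}N^{-1}I$. As $\LC|x|^2=2N-2|x|^2$, these estimates
imply (2).

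If $\Psi(x)\leq c\ve B$ then $R(x)\leq c\ve B^{-5}$. Hence there exists
$t\leq B^{-4}$ such that
$H_{1,t}(x)^2+H_{2,t}(x)^2\leq c\ve/B\leq c\ve^2$. Also,
$$
|P_th(s)-h(s)|\leq C\ve^{-1}(t|s|+\sqrt t),\qquad
\frac1N\sum_n|x_n|\leq\sqrt{c\ve B}.
$$
Therefore $|H_{i,0}(x)|\leq C\sqrt c\,\ve$ for $i=1,2$. Since
$\E\,\alpha_2(Z/\ve)\leq2\ve$, the estimate for $H_{2,0}$ bounds the number of
indices with $|x_n|\leq\ve$. For all other indices
$h_{1,n}(x_n)=a_n\,\sign x_n$, and (3) follows.
\end{proof}

\subsection{A balancing lemma}\label{S3.2}

The following lemma is the principal step towards our main results.

\begin{lemma}\label{L3.2}
Let $d(G)\leq d$, $d\geq3$, $0<\ve\leq1$ and
$N\geq C(\ve^{-1}\log d)^{28}$. Then for any functions
$a_1,\ldots,a_N:\Om\to[-1,1]$ there exist functions
$\sigma_1,\ldots,\sigma_N:\Om\to\{-1,1\}$ such that, for every $g\in\Om$,
\begin{enumerate}
\item[(1)]
$\bigl|\sum_na_n(g)\,\sigma_n(g)\bigr|\leq\ve N$,
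\item[(2)]
at most $\ve N$ of the functions $\sigma_n$ are nonconstant on $U(g)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By compactness we may assume that $G$ is finite, and then that it is
connected. It is sufficient to obtain (1) and (2) with $C\ve$ in place of
$\ve$. Denote
$$
B:=\ve^{-1}\log d,\qquad\beta:=B^2,\qquad\ga:=B^{-6}N^{-1/2},
$$
and let $\Psi_g$ be the function given by Lemma \ref{L3.1} for the vector
$(a_n(g))_{n\leq N}$. If $N/B^{28}$ exceeds a suitable absolute constant then
\begin{equation}\label{3.1}
\ga\leq1/8,\qquad\theta\leq\ga/40,\qquad\beta^2\ga\leq1,\qquad\beta^2\leq N.
\end{equation}
Further on $h$ always runs over $U(g)$, and $\de f$ stands for $f(h)-f(g)$.

\smallskip\noindent 1. \
Given $x=(x_1,\ldots,x_N):\Om\to\R^N$ and $\xi:\Om\to[0,\infty)$, let
$W^n_{gh}:=\cosh(\beta\,\de x_n)$ and
$$
F(x,\xi)\ :=\ \sum_g\xi(g)\,e^{\Psi_g(x(g))}
\prod_{n=1}^N\Bigl(\sum_hW^n_{gh}\,\xi(h)\Bigr)^{1/N}.
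$$
Denote by $\la(x)$ the maximum of $F(x,\xi)/\sum_g\xi(g)^2$ over $\xi\ne0$.
Taking $\xi=\one_{\{g\}}$ and $\xi=\one_{U(g)}$, we see that $\la(x)\geq1$ and
\begin{equation}\label{3.2}
\Psi_g(x(g))+\frac1N\sum_n\max_h\log W^n_{gh}\ \leq\ \log\la(x)+\log d,
\qquad\forall g\in\Om.
\end{equation}
In particular, the continuous function $\la(x)$ tends to infinity with $x$.
From now on $x$ is a point at which it attains its minimum $\la$. Since
$\la\leq\la(0)\leq d\exp(CB^8)$, the estimate \eqref{3.2} and Lemma
\ref{L3.1}(1) imply that
\begin{equation}\label{3.3}
T:=\max_{n,g}|x_n(g)|\leq CB^4\sqrt N,\qquad\text{and so}\qquad
\beta T\ga\leq C.
\end{equation}
In the parts 2--6 we shall prove that $\log\la\leq C\log d$.

\smallskip\noindent 2. \
Let $\phi$ be a maximizing function $\xi$ for this $x$. It is strictly
positive. Otherwise it would vanish at a neighbour of a point of its support,
and raising this value to a small $s$ would increase $F$ by at least a multiple
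of $s$, and the denominator only by $s^2$.

Let $y_g$ be the $g$th term of the sum $F(x,\phi)$, and let
$$
\om^n_{gh}:=\frac{W^n_{gh}\,\phi(h)}{\sum_{h'\in U(g)}W^n_{gh'}\,\phi(h')}\,,
\qquad p_{gh}:=\frac1N\sum_n\om^n_{gh}\,,\qquad m_{gh}:=y_g\,p_{gh}\,.
$$
We denote by $\E_g$ the average over the pairs $(n,h)$ with the weights
$\om^n_{gh}/N$. The Euler equation for $\phi$ reads
\begin{equation}\label{3.4}
\pi_g\ :=\ \la\,\phi(g)^2\ =\ \frac12\sum_h(m_{gh}+m_{hg}).
\end{equation}
Consequently, for every real function $f$,
\begin{equation}\label{3.5}
\sum_g\pi_gf(g)^2-\sum_{g,h}m_{gh}f(g)f(h)\ =\
\frac12\sum_{g,h}m_{gh}(\de f)^2\ =:\ \EC(f).
\end{equation}

Let us equip the functions on $\Om$ with the Hilbert norm
$\|f\|^2:=\sum_gy_gf(g)^2$. Let $\MC$ be the span of the eigenfunctions of the
form $\EC$ whose eigenvalues do not exceed $\ga$, and let $f_1,\ldots,f_\nu$
be an orthonormal basis of $\MC$. Constants belong to $\MC$, so $\nu\geq1$.
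Define
$$
M_g:=\sum_if_i(g)^2,\qquad S_{gh}:=\sum_i(\de f_i)^2,\qquad
[\,f\,]:=\sum_gy_gM_gf(g).
$$
Then
\begin{equation}\label{3.6}
[\,1\,]=\nu,\qquad\sum_{g,h}m_{gh}S_{gh}\leq2\ga\nu,\qquad
\bigl|\sqrt{M_g}-\sqrt{M_h}\,\bigr|\leq\sqrt{S_{gh}}\,.
\end{equation}
Inside square brackets, $\Psi$ and its derivatives stand for $\Psi_g$ and its
derivatives at the point $x(g)$.

\smallskip\noindent 3. \
Let $z:\Om\to\R^N$. We replace $x$ with $x+sz$ in the definitions of $y_g$,
$\om^n_{gh}$, $p_{gh}$ and $m_{gh}$, keeping $\phi$ and $\pi$ fixed. Dots will
denote derivatives at $s=0$. By the inequality between the arithmetic and
geometric means, for all $f\geq0$ we have
\begin{align*}
F(x+sz,\phi f)\ &=\
\sum_gy_g(s)f(g)\prod_n\Bigl(\sum_h\om^n_{gh}(s)f(h)\Bigr)^{1/N}\\
&\leq\ \sum_{g,h}m_{gh}(s)f(g)f(h).
\end{align*}
Since $\la(x+sz)\geq\la$, the largest eigenvalue of the quadratic form
$$
\sum_{g,h}m_{gh}(s)f(g)f(h)-\sum_g\pi_gf(g)^2
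$$
is nonnegative for all $s$. By \eqref{3.5}, at $s=0$ this eigenvalue is zero
and simple, and its eigenfunctions are the constants. Therefore for small $s$
it has an eigenfunction of the form $1+su+O(s^2)$. Substituting this function
into the form, we obtain
\begin{equation}\label{3.7}
\sum_{g,h}\dot m_{gh}=0,\qquad
\frac12\sum_{g,h}\ddot m_{gh}+\sum_{g,h}\dot m_{gh}\,(u(g)+u(h))-\EC(u)\geq0.
\end{equation}

Let $\Phi(g):=\log y_g$. Then $\sum_h\dot m_{gh}=y_g\dot\Phi(g)$ and
$\sum_h\ddot m_{gh}=y_g(\ddot\Phi(g)+\dot\Phi(g)^2)$, where
\begin{align}
\dot\Phi(g)\ &=\ \Psi'_g\cdot z(g)
+\beta\,\E_g\bigl(\tanh(\beta\,\de x_n)\,\de z_n\bigr),\label{3.8}\\
\ddot\Phi(g)\ &\leq\ \Psi''_gz(g)\cdot z(g)+\beta^2\,\E_g(\de z_n)^2.\notag
\end{align}
Denote $V(z):=\beta^2\sum_gy_g\,\E_g(\de z_n)^2$. We have
$\sum_h\dot p_{gh}=0$ and
$$
\sum_h\frac{\dot p_{gh}^2}{p_{gh}}\ \leq\
\frac1N\sum_{n,h}\frac{(\dot\om^n_{gh})^2}{\om^n_{gh}}\ \leq\
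\beta^2\,\E_g(\de z_n)^2.
$$
Here the first step is the Cauchy--Schwarz inequality. The second holds
because, for each $n$, the sum over $h$ is the variance of
$\dot W^n_{gh}/W^n_{gh}$ with respect to the weights $\om^n_{gh}$. It follows
that
$$
\sum_{g,h}\dot m_{gh}\,\de u\ \leq\
\sum_{g,h}\frac{\dot m_{gh}^2}{m_{gh}}+\frac12\,\EC(u)\ \leq\
\|\dot\Phi\|^2+V(z)+\frac12\,\EC(u).
$$
If $\dot\Phi$ is orthogonal to $\MC$ then also
$$
2\sum_{g,h}\dot m_{gh}\,u(g)\ =\ 2\sum_gy_g\dot\Phi(g)u(g)\ \leq\
2\,\|\dot\Phi\|\sqrt{\EC(u)/\ga}\ \leq\
\frac2\ga\,\|\dot\Phi\|^2+\frac12\,\EC(u).
$$
Since $u(g)+u(h)=2u(g)+\de u$, these estimates and \eqref{3.7} show that
\begin{equation}\label{3.9}
Q(z)\ :=\ \sum_gy_g\,\Psi''_gz(g)\cdot z(g)+3V(z)+\frac5\ga\,\|\dot\Phi\|^2
\ \geq\ 0\quad\text{if }\dot\Phi\perp\MC.
\end{equation}

\smallskip\noindent 4. \
Consider the quadratic form $Q$ on the space $\MC^N$ of maps $z$ with all
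components in $\MC$. The condition $\dot\Phi\perp\MC$ amounts to $\nu$ linear
equations for $z$. Hence $Q$ has at most $\nu$ negative eigenvalues. By Lemma
\ref{L3.1}(2), none of them is smaller than $-\theta$, and thus
$\tr Q\geq-\theta\nu$.

Let us calculate the trace in the orthonormal basis $\{f_ie_n\}$, where $e_n$
are the coordinate vectors of $\R^N$. The first term of $Q$ contributes
$[\,\tr\Psi''\,]$. The second contributes
$3\beta^2\sum m_{gh}S_{gh}\leq6\beta^2\ga\nu$. If $z=f_ie_n$ then, by
\eqref{3.8},
$$
\dot\Phi(g)^2\ \leq\ 2f_i(g)^2\,(\Psi'_g\cdot e_n)^2
+\frac{2\beta^2}{N^2}\sum_h\om^n_{gh}\,(\de f_i)^2.
$$
Therefore the third term contributes at most
$10\ga^{-1}[\,|\Psi'|^2\,]+20\beta^2\nu/N$. In view of \eqref{3.1} and Lemma
\ref{L3.1}(2), we arrive at
\begin{equation}\label{3.10}
[\,\tr\Psi''\,]\ \geq\ -\frac14\,[\,\Psi\,]-C\nu.
\end{equation}

\smallskip\noindent 5. \
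Now let $z(g):=M_g\,x(g)$, so that
$\de z_n=M_h\,\de x_n+x_n(g)\,(M_h-M_g)$. By \eqref{3.6},
$$
M_h\geq\frac12M_g-S_{gh}\,,\qquad|M_h-M_g|\leq2\sqrt{M_gS_{gh}}+S_{gh}\,.
$$
Since $r\tanh r\geq\log\cosh r\geq0$ for all real $r$, and
$$
2\beta\,|x_n(g)|\sqrt{M_gS_{gh}}\ \leq\ \frac14M_g\,x_n(g)^2+4\beta^2S_{gh}\,,
$$
we have
$$
\beta\tanh(\beta\,\de x_n)\,\de z_n\ \geq\
\frac12M_g\log W^n_{gh}-\frac14M_g\,x_n(g)^2-(4\beta^2+3\beta T)\,S_{gh}\,.
$$
Let $\Lambda(g):=\E_g\log W^n_{gh}$. The first relation in \eqref{3.7} says
that $\sum_gy_g\dot\Phi(g)=0$. Using \eqref{3.8}, \eqref{3.1}, \eqref{3.3},
\eqref{3.6} and Lemma \ref{L3.1}(1), we deduce that
$$
[\,x\cdot\Psi'\,]\ \leq\ \frac14\,[\,\Psi\,]-\frac12\,[\,\Lambda\,]+C\nu.
$$
Together with \eqref{3.10}, this gives
$[\,\LC\Psi\,]\geq\frac12[\,\Lambda\,]-\frac12[\,\Psi\,]-C\nu$. On the other
hand, $\LC\Psi_g\leq3-\Psi_g$. Hence
\begin{equation}\label{3.11}
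[\,\Psi+\Lambda\,]\ \leq\ C\nu.
\end{equation}

\smallskip\noindent 6. \
The entropy of a distribution on $U(g)$ is at most $\log d$. Therefore
$$
\log\sum_hW^n_{gh}\,\phi(h)\ \leq\
\sum_h\om^n_{gh}\log\bigl(W^n_{gh}\,\phi(h)\bigr)+\log d.
$$
Averaging over $n$ and recalling the definition of $y_g$, we get
\begin{equation}\label{3.12}
\log\la\ \leq\ \Psi_g(x(g))+\Lambda(g)+\log d+\sum_hp_{gh}L_{gh}\,,
\end{equation}
where $L_{gh}$ is the positive part of $\log(\sqrt{\pi_g\pi_h}/y_g)$. Since
$y_g\geq\phi(g)\phi(h)$ and $\log r\leq\log d+r/d$, we have the two estimates
$$
L_{gh}\leq\log\la,\qquad
L_{gh}\leq\log d+\frac{\sqrt{\pi_g\pi_h}}{d\,y_g}\,.
$$
From \eqref{3.6} and the inequality $\ga\leq1/8$ it follows that
$$
\sum m_{gh}\sqrt{M_gS_{gh}}\leq\frac\nu2\,,\qquad
\sum m_{gh}M_h\leq\frac{9\nu}4\,,\qquad
\sum m_{gh}\sqrt{M_gM_h}\leq\frac{3\nu}2\,.
$$
In particular, $\sum_g\pi_gM_g\leq2\nu$ by \eqref{3.4}. Let us write
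$M_g\leq\sqrt{M_gS_{gh}}+\sqrt{M_gM_h}$, and use the first estimate for
$L_{gh}$ with the first summand and the second with the second. As
$m_{gh}\leq y_g$, we obtain
$$
\sum_{g,h}m_{gh}M_gL_{gh}\ \leq\ \frac\nu2\log\la+\frac{3\nu}2\log d
+\frac1d\sum_{g,h}\sqrt{\pi_gM_g\,\pi_hM_h}\,.
$$
The last term does not exceed $\sum_g\pi_gM_g\leq2\nu$, because
$\#\,U(g)\leq d$. Now we multiply \eqref{3.12} by $y_gM_g$, sum over $g$ and
apply \eqref{3.11}. The result is
$$
\nu\log\la\ \leq\ C\nu+\frac{5\nu}2\log d+\frac\nu2\log\la.
$$
Thus $\log\la\leq C\log d$.

\smallskip\noindent 7. \
Let $\sigma_n:=\sign x_n$, and fix $g\in\Om$. By \eqref{3.2},
$\Psi_g(x(g))\leq C\log d=C\ve B$. Lemma \ref{L3.1}(3) gives (1) with $C\ve$,
and shows that $|x_n(g)|\leq\ve$ for at most $C\ve N$ indices $n$. Since
$\log\cosh r\geq|r|-1$, the estimate \eqref{3.2} also implies that
$$
\frac1N\sum_n\max_h|\de x_n|\ \leq\ C\beta^{-1}\log d\ \leq\ C\ve^2.
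$$
Hence $\max_h|\de x_n|>\ve$ for at most $C\ve N$ indices. For all the
remaining indices $\sigma_n$ is constant on $U(g)$.
\end{proof}

\begin{corollary}\label{C3.3}
Let $d(G)\leq d$, $d\geq3$, $0<\ve\leq1$, $r\in\N$ and
$N\geq C(r\ve^{-1}\log d)^{28}$. Then for any $J=2^r$ functions
$u_1,\ldots,u_J:\Om\to[0,1]$ there exist maps
$\tau_1,\ldots,\tau_N:\Om\to\{1,\ldots,J\}$ such that, for every $g\in\Om$,
\begin{enumerate}
\item[(1)]
$\bigl|N^{-1}\sum_nu_{\tau_n(g)}(g)-J^{-1}\sum_ju_j(g)\bigr|\leq\ve$,
\item[(2)]
at most $\ve N$ of the maps $\tau_n$ are nonconstant on $U(g)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let us identify $\{1,\ldots,J\}$ with $\{-1,1\}^r$ and choose the coordinates
of $\tau_n$ one after another. Denote by $E_{i,n}(g)$ the mean of $u_j(g)$
over those $j$ whose first $i$ coordinates agree with $\tau_n(g)$. If
$\sigma_n$ is the $i$th coordinate of $\tau_n$ then
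$E_{i,n}-E_{i-1,n}=a_n\sigma_n$, where $|a_n|\leq1$ and $a_n$ depends only on
the coordinates chosen earlier. It remains to apply Lemma \ref{L3.2} at each
of the $r$ steps, with $\ve/r$ in place of $\ve$, and to add up the errors.
\end{proof}

\subsection{The theorems of Birkhoff and K\"onig}\label{S3.3}

We can now prove the analogues of (II$'$) and (II).

\begin{theorem}\label{T3.4}
Let $\KC$ be local with respect to a graph $G$ with $d(G)\leq d$, where
$d\geq3$. If $0<\ve\leq1$ and $N\geq C(\ve^{-1}\log d)^{56}$ then for every
$w\in\cconv\KC$ there exist $v_1,\ldots,v_N\in\KC$ such that
$$
\sup_{g\in\Om}\Bigl|\,w(g)-\frac1N\sum_{n=1}^Nv_n(g)\Bigr|\ \leq\ \ve.
$$
\end{theorem}

\begin{proof}
By Theorem \ref{T2.2}, the function $w$ is uniformly within $\ve/3$ of the
mean of some $u_1,\ldots,u_J\in\KC$, where $J=2^r$ and
$r\leq C\log(d/\ve)\leq C\ve^{-1}\log d$. Let $\tau_n$ be given by Corollary
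\ref{C3.3} with $\ve/3$ in place of $\ve$. For each $n$, the sets
$$
A_{n,j}:=\{g:\tau_n\equiv j\text{ on }U(g)\},\qquad j=1,\ldots,J,
$$
are pairwise separated. Therefore $v_n:=\sum_ju_j\one_{A_{n,j}}$ belongs to
$\KC$. For every $g$, we have $v_n(g)=u_{\tau_n(g)}(g)$ for all but at most
$\ve N/3$ indices $n$, and the theorem follows.
\end{proof}

The next theorem is the estimate ($*$). Note that its constant does not depend
on the sizes of the sets $\Om_j$.

\begin{theorem}\label{T3.5}
If $\ka(\Om)\leq k$ and $k\geq2$ then
$$
\chi(\mu)\ \leq\ C\,(\log k)^{56}\,\chi^*(\mu)
$$
for every function $\mu:\Om\to\N$.
\end{theorem}

\begin{proof}
Let $t:=\chi^*(\mu)<\infty$. Replacing each point $g$ with $\mu(g)$ copies, we
may assume that $\mu\equiv1$. Indeed, a random element of $\PC^0(\Ga)$ with
the expectation $\mu/t$ is turned into one with the expectation $1/t$ by
choosing a uniformly random copy of each point of its support. Then
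$\#\,\Om_j\leq t$, and the degrees of the associated graph $G$ do not exceed
$kt$. Let $m:=\lceil t\rceil$, and let $J$ be the least power of two such that
$J\geq4k(k+1)$.

\smallskip\noindent 1. \
We apply Lemma \ref{L2.1} with $q\equiv1/t$ and $\eta=1/k$, so that
$a,b\leq k$. The steps are grouped into $J$ rounds of $m$ steps each. A point
is said to be {\it chosen} at the $n$th step if it belongs to $\supp v_n$. Let
$F_n$ be the set of points which have not yet been chosen in the current
round. We take $w_n:=t^{-1}\one_{F_n}$, and let $\KC_n$ consist of the
functions from $\PC^0(\Ga)$ supported in $F_n$.

Let $u_j$ be the characteristic function of the set of points chosen in the
$j$th round, and $s(g):=\sum_ju_j(g)$. A round in which $g$ is not chosen adds
at least one to $\sum_nw_n(g)$. Hence \eqref{2.1} gives
$$
J-s(g)\ <\ 2s(g)+k(k+1)+1.
$$
Both sides are integers, so $s(g)\geq J/4$ for all $g$.

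\smallskip\noindent 2. \
Let us call $i\in\{1,\ldots,m\}$ a {\it position} of $g$ if $g$ is chosen at
the $i$th step of some round. Let $G'$ be the subgraph of $G$ formed by the
edges whose endpoints have a common position. Every point has at most $J$
positions. In each set of the family $\Ga$, at most $J$ points have a given
position, since at most one point of the set is chosen at each step. Therefore
$d(G')\leq kJ^2$.

Let us apply Corollary \ref{C3.3} to the graph $G'$ and the functions $u_j$,
with $\ve=1/10$. We obtain maps $\tau_1,\ldots,\tau_N$, where
$N\leq C(\log k)^{56}$. Since $1/4>2\ve$, for each $g$ there is an index $n$
such that $\tau_n$ is constant on the set formed by $g$ and its neighbours in
$G'$, and $g$ is chosen in the round $\tau_n(g)$, say at its $i$th step. We
give $g$ the colour $(n,i)$.

\smallskip\noindent 3. \
Suppose that two points $g$ and $h$, adjacent in $G$, have the same colour
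$(n,i)$. Then they have the common position $i$, so they are adjacent in $G'$,
and therefore $\tau_n(g)=\tau_n(h)$. Thus they were chosen at the same step of
the same round, which is impossible. Hence the characteristic functions of the
colour classes belong to $\PC^0(\Ga)$, and $\chi(1)\leq Nm\leq2Nt$.
\end{proof}

In view of Examples \ref{E1.4} and \ref{E1.3}, these theorems have the
following consequences.

\begin{corollary}\label{C3.6}
Every graph $G$ of maximum degree $\Delta\geq2$ satisfies
$\chi(G)\leq C(\log\Delta)^{56}\chi_f(G)$.
\end{corollary}

\begin{corollary}\label{C3.7}
Consider a finite family of events $E_g$ in a product space, each of which
shares coordinates with fewer than $d$ others, where $d\geq3$. Let $\mathbb P$
be an arbitrary probability measure, not necessarily a product measure. If
$0<\ve\leq1$ and $N\geq C(\ve^{-1}\log d)^{56}$ then there is a sequence of $N$
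points such that every $E_g$ contains at least $(\mathbb P(E_g)-\ve)N$ of its
terms.
\end{corollary}

\begin{remark}\label{R3.8}
The Kneser graph formed by the $m$-element subsets of a $3m$-element set has
$\chi_f=3$ and $\Delta\leq4^m$, while $\chi=m+2$ by \cite{L2}. Thus the
factors in Theorem \ref{T3.5} and Corollary \ref{C3.6} must be at least of the
order $\log k$ and $\log\Delta$. We do not know the best exponent.
\end{remark}

\subsection{Dimension growth}\label{S3.4}

Let $G$ be a connected graph of bounded degree with its path metric. It has
{\it property} A if for every $\de>0$ there exist a number $S$ and probability
measures $p_g$ on $\Om$ such that $p_g$ is supported within the distance $S$
from $g$, and $\|p_g-p_h\|_{l^1}\leq\de$ whenever $g\sim h$. Cayley graphs of
amenable groups have this property.

For $R\in\N$, let $G^R$ be the graph which joins the points at distance at
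most $R$. The {\it $R$-components} of a set are the components of the subgraph
of $G^R$ induced on it. Denote by $n_G(R)$ the least number of colours in a
colouring of $\Om$ such that the $R$-components of the colour classes have
uniformly bounded diameters. The function $n_G(R)-1$ is the {\it dimension
growth} of $G$, see \cite{DS}.

\begin{theorem}\label{T3.9}
If $G$ is connected, $d(G)\leq d$ and $d\geq3$ then the following conditions
are equivalent:
\begin{enumerate}
\item[(1)]
$G$ has property {\rm A};
\item[(2)]
$n_G(R)\leq C(R\log d)^{56}$ for all $R\in\N$;
\item[(3)]
$n_G(R)^{1/R}\to1$ as $R\to\infty$.
\end{enumerate}
\end{theorem}

\begin{proof}
Clearly, (2) implies (3). Ozawa \cite{Oz} proved that a metric space has
property A if the least multiplicity of a uniformly bounded covering with
Lebesgue number $R$ grows subexponentially in $R$. The $R$-neighbourhoods of
the $2R$-components of the colour classes form such a covering, of
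multiplicity at most $n_G(2R)$. Thus (3) implies (1).

Assume (1) and take $\de:=d^{-R}/2$. We couple the measures $p_g$ in the
standard way. Let $\{e_z\}_{z\in\Om}$ be independent exponential variables of
mean one, and let $s(g)$ be the point $z$ which minimizes $e_z/p_g(z)$. If
$g\sim h$ then
$$
\mathbb P\bigl(s(g)=s(h)\bigr)\ \geq\
\frac{\sum_z\min\{p_g(z),p_h(z)\}}{\sum_z\max\{p_g(z),p_h(z)\}}\ \geq\ 1-\de.
$$
Let $Y$ be the set of points $g$ such that $s$ is constant on the ball of
radius $R$ about $g$. This ball has a spanning tree with fewer than $d^R$
edges, so $\mathbb P(g\in Y)\geq1/2$. The map $s$ is constant on each
$R$-component of $Y$, and hence these components have diameters at most $2S$.

Let $\KC$ consist of the characteristic functions of all sets whose
$R$-components have diameters at most $2S$. It is local with respect to $G^R$,
and $d(G^R)\leq d^R$. Applying Theorem \ref{T3.4} to $w=\E\one_Y$ with
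$\ve=1/4$, we cover $\Om$ by at most $C(R\log d)^{56}$ such sets. This proves
(2).
\end{proof}

\begin{remark}\label{R3.10}
By Theorem \ref{T3.9}, the dimension growth of a finitely generated group is
polynomial as soon as it is subexponential. The theorem places no bound on the
diameters of the components in terms of $R$. It is therefore compatible with
the exponential lower bounds in the corrected version of \cite{DS}, which
assume such a bound.
\end{remark}

\end{document}
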